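# Monogenic functions determined by one asymptotic expansion on the unit circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of one-dimensional small divisor problems are monogenic functions of the multiplier, defined outside small holes around the roots of unity. Herman asked whether they belong to a quasianalytic class. Marmi and Sauzin showed that quasianalytic Carleman classes fail at quadratic irrationals, and found a substitute at points of constant type.

We prove that their full space of monogenic functions is quasianalytic in Hadamard's sense at every Brjuno point. More generally, for holes of size $e^{-\omega(m)}$ around the roots of order $m$, with $\omega$ regular, we give a necessary and sufficient condition for quasianalyticity at a given point of the circle. It consists of the divergence of $\sum\omega(m)/m^2$ and an explicit condition on the continued fraction. We apply the result to Gammel's series, to the Siegel problem and to circle diffeomorphisms.

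**Contents**

1. Introduction
2. Monogenic functions and their asymptotic expansions
3. Quasianalyticity at non-exceptional points
4. Flat monogenic functions
5. Conclusions and applications

Appendix

## 1. Introduction

**1.1** Let $g(z)=\sum_{n\ge1}g_nz^n$ be a convergent series. The cohomological equation $f(qz)-f(z)=g(z)$ is solved by
$$f_g(q,z)=\sum_{n\ge1}\frac{g_nz^n}{q^n-1}.$$
This is holomorphic in $q$ on both sides of the unit circle $\mathbb S^1$, and in general its singularities at the roots of unity forbid analytic continuation.

Following Herman [He], Marmi and Sauzin [MS1] remove from an annulus a hole of size roughly $\gamma e^{-\alpha m}$ around each root of order $m$. Letting $\gamma$ decrease to $0$ gives compact sets $K_j$. They prove that $f_g$ belongs to the space $\mathcal M$ of functions which are $\mathcal C^1$-holomorphic on every $K_j$. These are monogenic functions in the sense of Borel [Bo].

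Let $\lambda=e^{2\pi iy}$ with $y$ irrational, and let $m_k$ be the denominators of the convergents of $y$. If $\log m_{k+1}=o(m_k)$, every element of $\mathcal M$ has an asymptotic expansion at $\lambda$. Does this expansion determine the function?

**1.2** The question goes back to Borel, and in this setting to Herman [He, p. 82]. The following is known.

The uniqueness theorem of Borel and Winkler [Wk] needs holes much smaller than $e^{-m^2}$, so it does not apply [MS1, Remark 2.4]. At quadratic irrationals, the solution for $g=z/(1-z)$ lies in no quasianalytic Carleman class with non-decreasing defining sequence [MS1, Theorem 3.4]. The positive result at irrational points is [MS1, Theorem 4.4]. It requires $y$ to be of constant type, concerns a special space built with Hadamard products in $z$, and gives nothing for a fixed value of $z$.

Later, [MS2] showed that monogenic functions are determined by their values on any set of positive length, or by their Taylor series at a point off $\mathbb S^1$. This kind of uniqueness was carried over to KAM curves in [CMS] and to billiard-like maps in [FKT]. Quasianalyticity at points of the circle is left open in [MS2, §3], and I know of no later result on it.

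**1.3** We answer the question for holes of size $e^{-\omega(m)}$, where $\omega$ is any regular weight (Theorem 2.1). The space is quasianalytic at $\lambda$ if and only if
$$\sum_{m\ge1}\frac{\omega(m)}{m^2}=\infty$$
and $y$ avoids an explicit exceptional set. For $\omega(m)=\alpha m$, no Brjuno number is exceptional. So the whole space $\mathcal M$ is quasianalytic at every Brjuno point, and in particular at every Diophantine point. Exceptional points do exist.

The weight $m/\log m$ is still on the quasianalytic side. This margin allows us to treat two nonlinear problems at every Brjuno point.

**1.4** The proof sends $\lambda$ to infinity and views a flat function as the Cauchy transform of a density with vanishing moments. Polynomials with multiple zeros at the convergents of $y$ force this transform to decay like $\exp(-|z|^{1/5})$ on the imaginary axis. Because Farey fractions are well separated, this decay improves itself until the function must vanish.

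Several ideas are classical. Testing against polynomials, and building flat functions as reciprocals of lacunary products, come from Bernstein's approximation problem. Passing smallness back and forth between a half-plane and its boundary is in the spirit of the theorems of Beurling and Volberg on the logarithmic integral (see [Be], [Ko]). One of our two counterexamples uses theorems of Ingham [In] and of Mitkovski and Poltoratski [MP].

**1.5** Section 2 states the criterion. Section 3 proves that it is sufficient and Section 4 that it is necessary. Section 5 gives applications. Two arithmetical lemmas are proved in the Appendix.

We write $\mathcal R$ for the set of roots of unity, $m(\Lambda)$ for the order of $\Lambda\in\mathcal R$, and $d^2\zeta$ for area measure. The letters $c,C$ denote positive constants which may change from line to line.

## 2. Monogenic functions and their asymptotic expansions

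We recall the spaces of [MS1], allowing a general size for the holes, and state the main theorem. We then represent monogenic functions as Cauchy transforms.

### 2.1 Domains and spaces

**Definition 2.1** *A weight is a continuous increasing function $\omega:[1,\infty)\to(0,\infty)$ such that $\theta(t)=\omega(t)/t$ is non-increasing and $\omega(2t)/\omega(t)$ tends to a limit $2^\sigma>1$. The weight is divergent if $\sum\omega(m)/m^2=\infty$.*

A weight satisfies $\omega(t)=t^{\sigma+o(1)}$. If it is divergent, then $\sigma=1$, and therefore
$$\theta(t)=t^{o(1)},\qquad \theta(8t)/\theta(t)\to1,\qquad \sum_j\theta(8^j)=\infty. \tag{2.1}$$

Fix $\kappa\in(0,1)$ and $d>0$. For a closed $1$-periodic set $X\subset\mathbb R$, put
$$K(X)=\{e^{2\pi ix}:\ \kappa\operatorname{dist}(\operatorname{Re}x,X)\le|\operatorname{Im}x|\le d\}.$$
Let $\gamma_j\downarrow0$, with $\gamma_0$ small, and let $\psi_j(m)=\gamma_je^{-\omega(m)}$. Let $C_{\psi_j}$ be the set of irrationals whose convergents satisfy $m_{k+1}\le1/\psi_j(m_k)$ for all $k$, and set $K_j=K(C_{\psi_j})$. The set $C_{\psi_j}$ is closed, and by [MS1, (2.5)],
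$$\bigcap_{n/m}\Big\{\big|x-\tfrac nm\big|\ge\tfrac{\psi_j(m)}m\Big\}\subset C_{\psi_j}\subset\bigcap_{n/m}\Big\{\big|x-\tfrac nm\big|>\tfrac{\psi_j(m)}{2m}\Big\}. \tag{2.2}$$
As in [MS1, Lemma 2.5], the second inclusion gives
$$\operatorname{dist}(\Lambda,K_j)\ge c_j\,e^{-\omega(m)}/m,\qquad m=m(\Lambda). \tag{2.3}$$

Let $B\ne\{0\}$ be a complex Banach space and $K\subset\mathbb C$ a compact set. The space $\mathcal C^1_{hol}(K,B)$ consists of the Whitney $\mathcal C^1$ maps $K\to B$ with $\bar\partial f=0$ on $K$. It is a Banach space. The norm is the largest of the suprema of $\|f\|$, of $\|f'\|$, and of $\|f(q')-f(q)-f'(q)(q'-q)\|/|q'-q|$. If $\operatorname{dist}(\Lambda,K)\ge\varrho$ with $\varrho\le1$, then
$$\|(q-\Lambda)^{-p}\|_{\mathcal C^1_{hol}(K)}\le2p\,\varrho^{-p-1}. \tag{2.4}$$
We set
$$\mathcal M_\omega(B)=\varprojlim\mathcal C^1_{hol}(K_j,B).$$
The space of [MS1] corresponds to $\omega(t)=\alpha t$.

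From now on $y\in(0,1)$ is irrational, with convergents $n_k/m_k$, and
$$\lambda=e^{2\pi iy},\qquad\Lambda_k=e^{2\pi in_k/m_k},\qquad\ell_k=\log(m_km_{k+1}).$$
We use the following standard facts [HW, Ch. X–XI]:
$$|\Lambda-\Lambda'|\ge\frac4{m(\Lambda)m(\Lambda')}\quad(\Lambda\ne\Lambda'),\qquad|\Lambda-\lambda|\ge\frac2{m(\Lambda)^2}\quad(\Lambda\notin\{\Lambda_k\}), \tag{2.5}$$
$$|\Lambda_k-\lambda|\asymp e^{-\ell_k},\qquad m_{k+2}\ge2m_k,\qquad e^{\ell_{k+1}}\ge2e^{\ell_k}. \tag{2.6}$$

### 2.2 The criterion of quasianalyticity

A space of functions is *quasianalytic at $\lambda$* if each element has an asymptotic expansion $\sum a_n(q-\lambda)^n$ there, and only the zero function has zero expansion.

**Definition 2.2** *Let $(w_k)$ be a positive sequence. We call $y$ exceptional for $(w_k)$ if there are an integer $N\ge1$ and integers $p_k\ge0$, infinitely many of them non-zero, such that*
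$$(p_k+1)\,w_k\le(N+p_0+\dots+p_k)\,\ell_k\qquad\text{whenever }p_k\ne0. \tag{2.7}$$

**Theorem 2.1 (Criterion of quasianalyticity)** *Let $\omega$ be a weight, and assume*
$$\ell_k=o(\omega(m_k)). \tag{2.8}$$
*Then $\lambda\in K_j$ for large $j$, and every element of $\mathcal M_\omega(B)$ has an asymptotic expansion at $\lambda$. The space $\mathcal M_\omega(B)$ is quasianalytic at $\lambda$ if and only if both of the following hold:*

*(i) $\sum\omega(m)/m^2=\infty$;*

*(ii) $y$ is not exceptional for $(\omega(m_k))$.*

Condition (2.8) is exactly what is needed for the expansions to exist (Remark 4.1).

Write $P_k=N+p_0+\dots+p_k$. Then (2.7) gives $1-P_{k-1}/P_k\le\ell_k/w_k$, while $P_k\to\infty$. Hence
$$\sum_k\ell_k/w_k<\infty\quad\Longrightarrow\quad y\text{ is not exceptional for }(w_k). \tag{2.9}$$

**Corollary 2.1** *For $\omega(t)=\alpha t$, the space $\mathcal M_\omega(B)$ is quasianalytic at $\lambda$ whenever $y$ satisfies the Brjuno condition $\sum(\log m_{k+1})/m_k<\infty$. If instead $(\log m_{k+1})/m_k\sim a/k$, it is quasianalytic at $\lambda$ for $a<\alpha$ and is not for $a>\alpha$.*

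*Proof:* The first statement follows from (2.9). In the second, $\ell_k/\omega(m_k)\sim a/(\alpha k)$. If $1<s<a/\alpha$, then (2.7) is satisfied with $P_k=\lfloor k^s\rfloor$ for large $k$. If $a/\alpha<s<1$, then (2.7) implies $P_k=O(k^s)$. Thus $P_k\ell_k/\omega(m_k)\to0$, which forces $p_k=0$ for large $k$. $\square$

### 2.3 Monogenic functions as Cauchy transforms

For the nonlinear applications, the size of a hole must be allowed to depend on the root and not only on its order.

**Definition 2.3** *A function $w:\mathcal R\to(0,\infty)$ is admissible if $w(\Lambda)\ge\omega(m(\Lambda))$ and $w_k:=w(\Lambda_k)$ satisfies $\ell_k=o(w_k)$. The holes are the closed discs of centre $\Lambda$ and radius*
$$\rho_\Lambda=\min\big(e^{-w(\Lambda)},\,|\Lambda-\lambda|/2\big).$$
*A $w$-density is a bounded measurable function $\mu$ with compact support which, in some neighbourhood of $\lambda$, vanishes outside the holes.*

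By (2.5) and (2.6),
$$\log\frac1{|\Lambda-\lambda|}=o(w(\Lambda))\qquad\text{as }m(\Lambda)\to\infty. \tag{2.10}$$
For a $w$-density $\mu$ we put
$$\hat\mu(q)=\iint\frac{\mu(\zeta)}{q-\zeta}\,d^2\zeta,\qquad a_n(\mu)=-\iint\frac{\mu(\zeta)}{(\zeta-\lambda)^{n+1}}\,d^2\zeta .$$
For every $q$, the integral of $1/|q-\zeta|$ over a set of area $\pi\rho^2$ is at most $2\pi\rho$. By (2.10), $\sum\rho_\Lambda|\Lambda-\lambda|^{-N}<\infty$ for all $N$. Therefore the $a_n(\mu)$ are well defined, and
$$\hat\mu(q)-\sum_{n<N}a_n(\mu)(q-\lambda)^n=(q-\lambda)^N\iint\frac{\mu(\zeta)\,d^2\zeta}{(\zeta-\lambda)^N(q-\zeta)}=O(|q-\lambda|^N). \tag{2.11}$$

Define
$$X_\gamma=\{x\in\mathbb R:\ |x-u|\ge\rho(u)\text{ for all }u\in\mathbb Q\},\qquad\rho(u)=\gamma e^{-w(e^{2\pi iu})}.$$

**Lemma 2.1** *Let $w$ be admissible and $\gamma$ small enough. Then $y\in X_\gamma$. If $X\supset X_\gamma$, every point near $\lambda$ outside $K(X)$ lies in a hole. Every $f\in\mathcal C^1_{hol}(K(X),B)$ equals $\hat\mu$ on $K(X)$, for a $B$-valued $w$-density $\mu$ which vanishes on $K(X)$ and for $|\zeta|>2e^{2\pi d}$.*

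*Proof:* By (2.10), we can choose $\gamma$ so that $60\gamma e^{-w(\Lambda)}\le\rho_\Lambda$ for all $\Lambda$. Then $y\in X_\gamma$.

Let $q=e^{2\pi i(x+iv)}\notin K(X)$ be near $\lambda$, and put $t=|v|/\kappa$. The interval $J=[x-t,x+t]$ is covered by the intervals $(u-\rho(u),u+\rho(u))$. We claim that one of those meeting $J$ has $\rho(u)>t/4$. This is clear if $t=0$.

If $t>0$ and the claim fails, their centres lie in an interval of length $3t$. All but one of the centres then have denominator at least $(3t)^{-1/2}$. The total length of these intervals is at most
$$\frac t2+4\sum_{m\ge(3t)^{-1/2}}me^{-\omega(m)},$$
which is less than $2t$ for small $t$. This is impossible.

For the $u$ given by the claim, $|x+iv-u|\le9\rho(u)$. Hence $|q-e^{2\pi iu}|\le60\rho(u)$, and $q$ is in a hole.

Finally, Whitney's theorem [Wh] extends $f$ to a $\mathcal C^1$ map $\tilde f$ supported in $|\zeta|\le2e^{2\pi d}$, with $\bar\partial\tilde f=0$ on $K(X)$. The Cauchy–Pompeiu formula gives $\tilde f=\hat\mu$ with $\mu=\bar\partial\tilde f/\pi$. $\square$

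Under (2.8), the function $w(\Lambda)=\omega(m(\Lambda))$ is admissible, and $C_{\psi_j}\supset X_{\gamma_j}$ by (2.2). Lemma 2.1 and (2.11) thus prove the assertions of Theorem 2.1 that precede the criterion.

## 3. Quasianalyticity at non-exceptional points

Throughout this section, $\omega$ is divergent, $w$ is admissible, and $y$ is not exceptional for $(w_k)$. We state a uniqueness theorem for Cauchy transforms, draw its consequences, and prove it in Sections 3.2–3.5.

### 3.1 A uniqueness theorem and its consequences

**Theorem 3.1 (Uniqueness for Cauchy transforms)** *Let $\mu$ be a $w$-density with $a_n(\mu)=0$ for all $n\ge0$. Then $\hat\mu$ vanishes on two open discs tangent to $\mathbb S^1$ at $\lambda$, one on each side.*

**Theorem 3.2** *Let $\gamma$ be as in Lemma 2.1 and let $X\supset X_\gamma$. Assume that $\kappa\operatorname{dist}(x,X)<d$ for all real $x$. Then $\mathcal C^1_{hol}(K(X),B)$ is quasianalytic at $\lambda$.*

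*Deduction of Theorem 3.2 from Theorem 3.1:* Linear functionals reduce the problem to $B=\mathbb C$. The set $K(X)$ is the closure of the union of the two connected open sets
$$\Omega^\pm=\{e^{2\pi ix}:\ \kappa\operatorname{dist}(\operatorname{Re}x,X)<\pm\operatorname{Im}x<d\}.$$
Write $f=\hat\mu$ by Lemma 2.1. If its expansion is zero, Theorem 3.1 shows that $f$ vanishes on an open subset of each $\Omega^\pm$. It then vanishes on $\Omega^\pm$, and on $K(X)$ by continuity. $\square$

For large $j$, Theorem 3.2 applies to $X=C_{\psi_j}$. This proves that (i) and (ii) are sufficient in Theorem 2.1. It also yields a linear summation process.

**Corollary 3.1** *Assume (2.8), (i) and (ii). Let $e^{-2\pi d}<|q|<e^{2\pi d}$ with $|q|\ne1$. There are numbers $c_{N,n}(q)$ such that every $f\in\mathcal M_\omega(B)$, with expansion $\sum a_n(q-\lambda)^n$, satisfies*
$$f(q)=\lim_{N\to\infty}\sum_{n\le N}c_{N,n}(q)\,a_n .$$

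*Proof:* Take $j$ so large that Theorem 3.2 applies and $q\in\Omega^+\cup\Omega^-$. Let $H_j=\{|\zeta|\le2e^{2\pi d}\}\setminus K_j$. If $\mu\in L^\infty(H_j)$ annihilates all the functions $(\zeta-\lambda)^{-n-1}$, then $\hat\mu(q)=0$ by Theorem 3.1 and analytic continuation. By the Hahn–Banach theorem, $1/(q-\zeta)$ is a limit in $L^1(H_j)$ of sums $-\sum_{n\le N}c_{N,n}(q)(\zeta-\lambda)^{-n-1}$. Integrate against the density of $f$. $\square$

### 3.2 Sending $\lambda$ to infinity

For the rest of Sections 3 and 4, the letter $z$ denotes the variable
$$z=i\,\frac{q+\lambda}{q-\lambda}=\cot\pi(x-y),\qquad q=e^{2\pi ix}.$$
Each root $\Lambda$ goes to a real point $z_\Lambda$ with $1+z_\Lambda^2=4/|\Lambda-\lambda|^2$. We write $z_k=z_{\Lambda_k}$. From (2.5) and (2.6),
$$|z_\Lambda-z_{\Lambda'}|\ge\frac{2|z_\Lambda z_{\Lambda'}|}{m(\Lambda)m(\Lambda')},\qquad|z_\Lambda|\le m(\Lambda)^2\ \ (\Lambda\notin\{\Lambda_k\}),\qquad|z_k|\asymp e^{\ell_k}\ \ (k\text{ large}). \tag{3.1}$$
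The hole at $\Lambda$ is mapped into the closed disc $D_\Lambda$ of centre $z_\Lambda$ and radius
$$r_\Lambda=(1+z_\Lambda^2)\,e^{-w(\Lambda)}.$$
By (2.10), there is $b_0$ such that $r_\Lambda\le e^{-w(\Lambda)/2}$ when $|z_\Lambda|\ge b_0$. In Sections 3.2–3.5 we consider only these roots.

Let $\mu$ be as in Theorem 3.1, and put $F(z)=\hat\mu(q)=\hat\mu(q)-\hat\mu(\lambda)$. The change of variable $s=z(\zeta)$ gives
$$F(z)=\iint\frac{\nu(s)}{z-s}\,d^2s,\qquad\nu(s)=\frac{-i\lambda\,|\zeta-\lambda|^4}{2(\zeta-\lambda)^2}\,\mu(\zeta).$$
The function $\nu$ is bounded. For some $b\ge2$, it vanishes outside the set
$$H=\{|s|\le b-1\}\cup\bigcup D_\Lambda,$$
which has finite area. Since $\iint(s-i)^n\nu\,d^2s=(2i\lambda)^{n+1}a_{n+1}(\mu)$, all moments of $\nu$ vanish. Consequently, for every polynomial $E$,
$$E(z)F(z)=\iint\frac{E(s)\nu(s)}{z-s}\,d^2s. \tag{3.2}$$
After dividing by a constant, we may assume
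$$|\nu|\le1,\qquad\iint\frac{|\nu(s)|}{|z-s|}\,d^2s\le1\quad\text{for all }z. \tag{3.3}$$

The half-plane $\Pi=\{\operatorname{Im}z\ge b\}$ is at distance at least $1$ from $H$. We will prove that $F=0$ on $\Pi$. The same argument applies to $\overline{F(\bar z)}$. As the half-planes $\pm\operatorname{Im}z>b$ correspond to tangent discs, Theorem 3.1 will follow.

### 3.3 Decay along the imaginary axis

The hypothesis that $y$ is not exceptional is used only here.

**Proposition 3.1** *For all large $Y$, $|F(iY)|\le\exp(-Y^{1/5})$.*

*Proof:* Let $R$ be large. The constants below do not depend on $R$. Put $e_k=e^{\ell_k}$, let $k_0$ be the first index with $e_k\ge R$, and set $P_{k_0-1}=N=\lfloor R^{1/4}\rfloor$.

For $k\ge k_0$, let $p_k$ be the largest integer $p\ge1$ such that
$$(p+1)w_k\le(P_{k-1}+p+4)\ell_k,$$
or $0$ if there is none. Set $P_k=P_{k-1}+p_k$. By maximality,
$$(p_k+2)w_k>(P_k+5)\ell_k. \tag{3.4}$$
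Since $\ell_k=o(w_k)$, we have $P_k\le2^{1/4}P_{k-1}$. By (2.6), it follows that $P_k\le(2e_k)^{1/4}$ for $k\ge k_0$.

Since $y$ is not exceptional, only finitely many $p_k$ are non-zero. So
$$E(s)=(s/R)^N\prod_{k\ge k_0}(1-s/z_k)^{p_k}$$
is a polynomial. If $k\ge k_0-1$ and $|s|\le Ce_{k+1}$, then
$$\prod_{l>k}|1-s/z_l|^{p_l}\le\exp\Big(C\sum_{l>k}P_k\,2^{(l-k)/4}\,2^{k-l}\Big)\le e^{CP_k}. \tag{3.5}$$
We estimate $\iint_H|E|$ in three parts.

a) Choose $C_1$ so that the disc $|s|\le C_1R$ contains $\{|s|\le b-1\}$, the $D_\Lambda$ with $|z_\Lambda|\le R+1$, and the $D_{\Lambda_k}$ with $k<k_0$. On this disc, (3.5) with $k=k_0-1$ gives $|E|\le e^{CN}$.

b) Let $\Lambda\notin\{\Lambda_k\}$ have order $m$, with $|z_\Lambda|>R+1$. For $s\in D_\Lambda$ we have $R\le|s|\le m^2+1$. Let $k\ge k_0-1$ be the least index with $e_{k+1}>|s|$. Then $P_k\le(2|s|)^{1/4}$, and each of the first $P_k$ linear factors of $E$ has modulus at most $|s|$. With (3.5), we obtain
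$$\log|E(s)|\le Cm^{1/2}\log(2m).$$
The area of $D_\Lambda$ is at most $\pi e^{-\omega(m)}$, and $\omega(m)=m^{1+o(1)}$. These discs therefore contribute $O(1)$ in total.

c) Let $k\ge k_0$. On $D_{\Lambda_k}$, each of the first $P_{k-1}$ linear factors is at most $Ce_k/R$, and $|1-s/z_k|\le Ce_ke^{-w_k}$. The area of the disc is at most $Ce_k^4e^{-2w_k}$. By (3.5) and then (3.4), its contribution is at most
$$C^{P_k}R^{-P_{k-1}}\exp\big((P_k+4)\ell_k-(p_k+2)w_k\big)\le e^{-\ell_k}$$
for large $R$. These terms have a bounded sum.

Altogether, $\iint_H|E|\le e^{C_2N}$. Take $Y=e^{C_2+1}R$. The $z_k$ are real, so $|E(iY)|\ge(Y/R)^N$. Now (3.2) gives $|F(iY)|\le e^{-N}$, and $N\asymp Y^{1/4}$. $\square$

### 3.4 Propagation of smallness among the holes

The next lemma is a two-constants theorem, with an error term that measures the effect of the holes.

**Lemma 3.1** *There are a constant $C$ and a function $\varepsilon(T)$, tending to $0$ as $T\to\infty$, with the following property. Let $T$ and $M$ be large, and let*
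$$x\in\mathbb R,\qquad1\le\eta\le T^2,\qquad0<U\le\omega(M)/4.$$
*Let $W$ be the closed disc of centre $x+ib$ and radius $\eta$. Assume that*
$$\log|F(\zeta)|\le-U(\operatorname{Im}\zeta-b)/\eta\qquad\text{on the upper half of }\partial W.$$
*Let $z\in\Pi$ satisfy $|z-x-ib|\le\eta/10$. Then*
$$\log|F(z)|\le\log3-U\Big(\frac14-g_0(z)-\varepsilon(T)-\frac{C\eta M}{T^2\theta(M)}\Big) \tag{3.6}$$
*in each of the following two cases:*

*(α) $W$ does not meet the disc $|s|\le T+1$, and $g_0=0$;*

*(β) $x=0$, $T+1<\min(|z|,\eta)$, and $g_0(\zeta)=\log(4\eta/|\zeta|)\big/\log(4\eta/(T+1))$.*

*Proof:* Let $G$ be the Cauchy transform of the restriction of $\nu$ to the union of $\{|s|\le b-1\}$ and the $D_\Lambda$ with $m(\Lambda)\le M$. It is continuous, and $|G|\le1$ by (3.3). Everywhere in the plane,
$$|F-G|\le2\pi\sum_{m>M}me^{-\omega(m)/2}\le e^{-\omega(M)/4}\le e^{-U}.$$

Let $\mathcal S$ be the finite set of roots such that $m(\Lambda)\le M$, $|z_\Lambda|\ge T$, and $D_\Lambda$ meets $W$. Remove from $W$ the discs $D_\Lambda$ with $\Lambda\in\mathcal S$, and the disc $|s|\le T+1$. The function $G$ is holomorphic in the interior $W'$ of what remains.

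For $\Lambda\in\mathcal S$, put
$$g_\Lambda(\zeta)=\frac{\log(4\eta/|\zeta-z_\Lambda|)}{\log(4\eta/r_\Lambda)}.$$
It is positive on $W$, harmonic on $W'$, and equal to $1$ on $\partial D_\Lambda$. In case (β), $g_0$ has the same properties relative to the disc $|s|\le T+1$.

Let $h$ be the Poisson integral in $W$ of $\max(\operatorname{Im}\zeta-b,0)/\eta$. Then $0\le h\le1$, and $h=1/\pi$ at the centre. By Harnack's inequality, $h(z)\ge9/(11\pi)>1/4$.

On $\partial W$ we have $|G|\le2e^{-Uh}$, and on the boundaries of the removed discs we have $|G|\le1$. The maximum principle therefore gives
$$\log|G|\le\log2-U\Big(h-g_0-\sum_{\mathcal S}g_\Lambda\Big)\quad\text{on }W'.$$
Adding the error $e^{-U}$ replaces $\log2$ by $\log3$. It remains to bound $\sum g_\Lambda(z)$.

The denominator of $g_\Lambda$ is at least $w(\Lambda)/2$. Its numerator at $z$ is at most $\log(4T^2)$.

Two distinct roots in $\mathcal S$ are at distance at most $4/T$. By (2.5), at most one of them has order less than $\sqrt T$. Its term is at most $C\log|z_\Lambda|/w(\Lambda)$, which tends to $0$ with $1/T$ by (2.10).

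Group the other roots according to $t/2<m(\Lambda)\le t$, where $t=2^{-l}M\ge\sqrt T$. By (3.1), the points $z_\Lambda$ of one group are separated by at least $\delta=2T^2/t^2$. The sum of their numerators is thus at most
$$2\log(4\eta)+\frac2\delta\int_0^{4\eta}\log\frac{4\eta}s\,ds=2\log(4\eta)+\frac{4\eta t^2}{T^2}.$$
Their denominators are at least $\omega(t)/4$. Summing over $t$, we have
$$\sum_t\frac{\log T}{\omega(t)}\to0\quad(T\to\infty),\qquad\sum_t\frac{t^2}{\omega(t)}=\sum_t\frac t{\theta(t)}\le\frac{2M}{\theta(M)}.$$
This proves (3.6). $\square$

### 3.5 Proof of Theorem 3.1

Suppose that $F$ does not vanish identically on $\Pi$. For $R\ge1$, let $A(R)$ be the largest $A\ge0$ such that
$$\log|F(z)|\le-A\,(\operatorname{Im}z-b)\qquad\text{for }z\in\Pi,\ |z-ib|\le R.$$
The function $A(R)$ is finite and non-increasing. By the maximum principle, it is enough to check the inequality on the semicircle $|z-ib|=R$.

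Denote by $(*_\beta)$ the statement that $A(R)\ge R^{\beta-1}$ for all large $R$.

**a) The statement $(*_{1/6})$ holds.** By Proposition 3.1, after dividing $\nu$ by a further constant, $\log|F(ib+iY)|\le-Y^{1/5}$ for all $Y\ge0$. The Phragmén–Lindelöf principle in a quadrant gives
$$\log|F(ib+re^{i\varphi})|\le-r^{1/5}\sin(\varphi/5)\le-\tfrac15r^{1/5}\sin\varphi,\qquad0\le\varphi\le\pi/2.$$
The other quadrant is symmetric. Hence $A(R)\ge R^{-4/5}/5$.

**b) The statement $(*_\beta)$ holds for every $\beta<1$.** Assume $(*_\beta)$ with $0<\beta<1$, and put $\xi=(1-\beta)/4$. Apply case (β) of Lemma 3.1 with
$$\eta=R,\qquad U=R^\beta,\qquad M=R^{\beta+\xi},\qquad T=R^{1-\xi}.$$
By (2.1), $U\le\omega(M)/4$ for large $R$, and
$$\frac{\eta M}{T^2\theta(M)}=R^{-\xi+o(1)}.$$
On the semicircle $|z-ib|=R':=R^{1-\xi/10}$, we have $g_0(z)\to1/10$. So $\log|F|\le-R^\beta/8$ there, and $A(R')\ge R^\beta/(8R')$.

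Thus $(*_{\beta'})$ holds for every $\beta'<\beta/(1-(1-\beta)/40)$. This bound is continuous in $\beta$ and exceeds $\beta$ on $(0,1)$. The supremum of the valid exponents therefore cannot be less than $1$.

We conclude that
$$a(R):=\sqrt{A(R)}=R^{o(1)}. \tag{3.7}$$

**c) There is $c_0>0$ such that, for all large $R$,**
$$a(R/8)\ge a(R)+c_0\min\big(a(R),\theta(R)\big). \tag{3.8}$$
Write $a=a(R)$ and $a_*=\max(1,a(1))$. Fix a small $\epsilon\le1/(8a_*)$, and set
$$\eta=\epsilon R\min(1,\theta(R)/a),\qquad U=a^2\eta,\qquad M=aR/a_*,\qquad T=R/10.$$
By (2.1) and (3.7), each of $\eta,U,M$ is $R^{1+o(1)}$. Since $M\le R$, we have $\theta(M)\ge\theta(R)$. Therefore
$$U\le\epsilon aR\,\theta(R)\le\frac{\omega(M)}4,\qquad\frac{\eta M}{T^2\theta(M)}\le100\,\epsilon .$$

For $x\in[R/4,R/2]$, the disc $W$ lies in $|z-ib|\le R$ and does not meet $|s|\le T+1$. Case (α) of Lemma 3.1 applies, by the definition of $A(R)$. If $\epsilon$ is small enough and $R$ is large, it gives
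$$\log|F(x+ib)|\le-U/5\qquad\text{for }x\in[R/4,R/2].$$

The function $-\log|F(z)|-a^2(\operatorname{Im}z-b)$ is superharmonic and non-negative in the half-disc of radius $R$. It is at least $U/5$ on the segment $ib+[R/4,R/2]$. By scaling and Hopf's lemma, the harmonic measure of this segment is at least $c(\operatorname{Im}z-b)/R$ when $|z-ib|\le R/8$. Hence
$$a(R/8)^2\ge a^2+\frac{cU}{5R}=a^2\Big(1+\frac{c\epsilon}5\min(1,\theta(R)/a)\Big),$$
and (3.8) follows.

**d) Conclusion.** Put $a_j=a(8^j)$ and $\theta_j=\theta(8^j)$. For $j$ larger than some $j_0$, we have both
$$a_{j-1}\ge a_j+c_0\min(a_j,\theta_j)\qquad\text{and}\qquad\theta_{j-1}\le(1+c_0)\theta_j.$$
So $a_j\ge\theta_j$ implies $a_{j-1}\ge\theta_{j-1}$. Only two possibilities remain.

If $a_j\ge\theta_j$ for all $j\ge j_0$, then $a_{j_0}\ge c_0\sum_{j>j_0}\theta_j=\infty$, which is absurd.

Otherwise $a_j<\theta_j$ for all large $j$. Then $a_j\le a_{j-1}/(1+c_0)$ for these $j$, which contradicts (3.7).

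Hence $F=0$ on $\Pi$. $\square$

## 4. Flat monogenic functions

We now show that each of the conditions (i) and (ii) is necessary. It suffices to treat $B=\mathbb C$. Both counterexamples are meromorphic in $\mathbb C\setminus\{\lambda\}$.

### 4.1 Exceptional points

**Proposition 4.1** *Assume (2.8), and let $y$ be exceptional for $(\omega(m_k))$. Then $\mathcal M_\omega(\mathbb C)$ contains a non-zero function with zero expansion at $\lambda$.*

*Proof:* Take $N$ and $(p_k)$ as in (2.7). Put
$$I=\{k:p_k\ne0\},\qquad P_k=N+p_0+\dots+p_k,\qquad\delta_k=|\Lambda_k-\lambda|.$$
By (2.8), $p_k=o(P_k)$. Hence $\log P_k=o(k)=o(\log m_k)$. For $k\in I$, (2.7) gives $\ell_k\ge\omega(m_k)/P_k=m_k^{\sigma+o(1)}$. Therefore
$$P_k\log m_k=o(\ell_k),\qquad k\in I. \tag{4.1}$$
Also $\delta_l\ge cm_k^{-2}$ for $l<k$.

Discard finitely many elements of $I$, adding their $p_k$ to $N$. We may then assume that, from one element of $I$ to the next, $\delta_k$ is divided by at least $10$ and $P_k$ at most doubles. Define
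$$f(q)=(q-\lambda)^{N+2}\prod_{k\in I}\Big(\frac{q-\lambda}{q-\Lambda_k}\Big)^{p_k}.$$
Since $\sum p_k\delta_k<\infty$, this is a non-zero meromorphic function on $\mathbb C\setminus\{\lambda\}$.

Let $k\in I$, and suppose that $\delta_k/2\le|q-\lambda|\le2\delta_k$ and $|q-\Lambda_k|\ge\delta_k/2$. The quotient $|q-\lambda|/|q-\Lambda_l|$ is at most $C\delta_km_k^2$ for $l<k$, and at most $4$ for $l=k$. The factors with $l>k$ have product at most $e^{CP_k}$. By (4.1),
$$|f(q)|\le S_k,\qquad S_k=\exp\big(-(P_k-p_k+2)\ell_k+o(\ell_k)\big). \tag{4.2}$$

Let $Q_k=\sum_{p=1}^{p_k}c_{k,p}(q-\Lambda_k)^{-p}$ be the polar part of $f$ at $\Lambda_k$. Cauchy's inequalities give $|c_{k,p}|\le S_k(\delta_k/2)^p$.

Fix $j$ and put $\varrho_k=c_je^{-\omega(m_k)}/m_k$. For large $k$ we have $\varrho_k\le\delta_k$. By (2.3), (2.4), (4.1) and (2.7), for large $k\in I$,
$$\|Q_k\|_{\mathcal C^1_{hol}(K_j)}\le2p_k^2S_k\delta_k^{p_k}\varrho_k^{-p_k-1}=\exp\big(-(P_k+2)\ell_k+(p_k+1)\omega(m_k)+o(\ell_k)\big)\le e^{-\ell_k}.$$
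So $Q=\sum Q_k$ belongs to $\mathcal M_\omega(\mathbb C)$.

The difference $f-Q$ is holomorphic away from $\lambda$. On the circles $|q-\lambda|=2\delta_k$, $k\in I$, we have $|f|\le S_k$ and $|Q|\le\sum_lp_lS_l<\infty$. By the maximum principle, $f-Q$ is bounded near $\lambda$, hence entire. Thus $f\in\mathcal M_\omega(\mathbb C)$, and $f$ has an expansion at $\lambda$.

At the points $q=\lambda(1+2\delta_k)$, (4.2) gives $f(q)=o(\delta_k^n)$ for every $n$. The expansion is therefore zero. $\square$

### 4.2 Non-divergent weights

We use two known results.

*Ingham's theorem* [In]. Suppose that $\vartheta(t)$ decreases to $0$ and $\int_1^\infty\vartheta(t)\,dt/t<\infty$. For every $a>0$, there is a non-zero continuous function supported in $[-a,a]$ whose Fourier transform is $O(e^{-|x|\vartheta(|x|)})$.

*The gap theorem* [MP, Theorem A and its Corollary]. Call a sequence of disjoint intervals $(I_n)$ *long* if
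$$\sum_n\frac{|I_n|^2}{1+\operatorname{dist}(0,I_n)^2}=\infty.$$
Let $Z\subset\mathbb R$ be separated. Suppose that no long sequence satisfies $\#(Z\cap I_n)/|I_n|\to0$. Then $Z$ carries a non-zero finite complex measure whose Fourier transform vanishes on an interval.

**Lemma 4.1** *For every irrational $y$, the set $Z=\{z_\Lambda:\ m(\Lambda)\le128|z_\Lambda|\}$ satisfies the hypotheses of the gap theorem.*

The proof is in Appendix A.1.

**Proposition 4.2** *Suppose that $\omega$ is not divergent. Let $y$ be any irrational, and let $L\ge3$. There is a non-zero function*
$$f(q)=\sum_{\Lambda\in\mathcal R}\frac{\tau_\Lambda}{q-\Lambda},\qquad|\tau_\Lambda|\le e^{-L\omega(m(\Lambda))},$$
*which belongs to $\mathcal M_\omega(\mathbb C)$ and is $O(|q-\lambda|^N)$ for every $N$ as $q\to\lambda$ radially.*

*Proof:* Let $\tau^0$ be a measure on $Z$ given by the gap theorem. After multiplication by a character, its Fourier transform vanishes on some interval $[-2a,2a]$.

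Ingham's theorem gives a function $\Phi\not\equiv0$ with spectrum in $[-a,a]$ and $|\Phi(x)|\le Ce^{-128L\omega(|x|)}$ for $|x|\ge1$. Translations preserve these properties. So we may assume that $\Phi$ does not vanish at some atom of $\tau^0$.

The measure $\tau=\Phi\tau^0$ is non-zero, and its Fourier transform vanishes near $0$. Since $\omega(128t)\le128\,\omega(t)$, its masses $\tau_\Lambda=\tau(\{z_\Lambda\})$ satisfy the required bound after normalization. All moments of $\tau$ converge absolutely, and therefore vanish.

Now $1/(\Lambda-\lambda)=(z_\Lambda-i)/(2i\lambda)$. Hence $\sum\tau_\Lambda(\Lambda-\lambda)^{-n}=0$ for all $n$, and
$$f(q)=(q-\lambda)^N\sum_\Lambda\frac{\tau_\Lambda}{(\Lambda-\lambda)^N(q-\Lambda)}.$$
On the ray through $\lambda$, this is $O(|q-\lambda|^{N-1})$.

By (2.3) and (2.4), the series defining $f$ converges normally in every $\mathcal C^1_{hol}(K_j,\mathbb C)$. Its poles accumulate only at $\lambda$, so $f$ is meromorphic elsewhere and is not zero. $\square$

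Propositions 4.1 and 4.2 complete the proof of Theorem 2.1.

*Remark 4.1* If (2.8) fails, some element of $\mathcal M_\omega(\mathbb C)$ has no expansion at $\lambda$. Consider
$$\sum_k\frac{e^{-3\omega(m_k)}}{z-z_k}.$$
As a function of $q$, it belongs to $\mathcal M_\omega(\mathbb C)$ by (2.3) and (2.4). It is the Cauchy transform of a positive measure, and this measure has an infinite moment. An expansion valid at both ends of the imaginary axis would have real coefficients, by symmetry. The Hamburger–Nevanlinna theorem [Ak, §3.2] would then make all the moments finite.

## 5. Conclusions and applications

We return first to the cohomological equation and to series with simple poles, and then turn to two nonlinear problems. The letter $z$ is again the dynamical variable.

### 5.1 The cohomological equation and Gammel's series

Let $g$ be holomorphic in $|z|<r$, and fix $|z_0|<r$. By [MS1, Theorem 2.2], the scalar function $q\mapsto f_g(q,z_0)$ belongs to $\mathcal M_\omega(\mathbb C)$ for $\omega(t)=\alpha t$ with $\alpha$ small. By Corollaries 2.1 and 3.1, it can be recovered from its own expansion at any Brjuno point. No knowledge of the dependence on $z$ is needed.

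For Borel–Wolff–Denjoy series we obtain a statement of Denjoy–Carleman type.

**Theorem 5.1** *Let $\omega$ be a weight and let $y$ be Diophantine. The series*
$$\sum_{\Lambda\in\mathcal R}\frac{\tau_\Lambda}{q-\Lambda},\qquad\tau_\Lambda=O(e^{-\omega(m(\Lambda))}),$$
*form a space which is quasianalytic at $\lambda$ if and only if $\sum\omega(m)/m^2=\infty$.*

*Proof:* These series belong to $\mathcal M_{\omega/3}(\mathbb C)$, by (2.3) and (2.4). Since $\ell_k=O(\log m_k)$, we have $\sum\ell_k/\omega(m_k)<\infty$. Apply (2.9) and Theorem 2.1 if $\omega$ is divergent, and Proposition 4.2 otherwise. $\square$

Gammel [Gam] considered the coefficients $e^{-m}$ and $e^{-\sqrt m}$. The first series lies in a space which is quasianalytic at every Brjuno point. The space defined by the second rate of decay is quasianalytic at no irrational point.

### 5.2 An application to two nonlinear problems

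**Lemma 5.1** *Let $y$ be a Brjuno number and let $\omega(t)=t/\log(t+2)$. There is an admissible $w$ with $\sum\ell_k/w_k<\infty$ such that, for small $\gamma$, the Brjuno series converges uniformly on $X_\gamma$ and is bounded there.*

The proof is in Appendix A.2. Fix such a set $X=X_\gamma$, and take $d>\kappa/2$. Since this weight is divergent, (2.9) and Theorem 3.2 show that $\mathcal C^1_{hol}(K(X),B)$ is quasianalytic at $\lambda$.

We combine this with two regularity theorems.

*Carminati and Marmi* [CM, §3.2]. Let $G(z)=z+O(z^2)$ be univalent in the unit disc. Let $h_G(q,z)=z+O(z^2)$ solve $h_G(q,qz)=qG(h_G(q,z))$. If the Brjuno series is bounded on $X$, there is $r>0$, independent of $G$, such that $h_G\in\mathcal C^1_{hol}(K(X),H^\infty(|z|<r))$.

*Risler* [Ris, Théorème 4], as presented in [MS1, §5.2]. Let $X$ be relatively compact among the Brjuno numbers, for the topology given by viewing the terms of the Brjuno series as an element of $\ell^1$. Lemma 5.1 provides this. Let $\Delta>0$. There is $\varepsilon>0$ with the following property. Suppose that $G$ is holomorphic in $|\operatorname{Im}z|<\Delta$, commutes with integer translations, and is $\varepsilon$-close there to a translation. Then for $e^{2\pi ix}\in K(X)$ there is a number $u_G(x)$ such that $G+u_G(x)$ is analytically conjugate to $z\mapsto z+x$. The function $u_G(x)-x$ is $\mathcal C^\infty$-holomorphic in $q=e^{2\pi ix}\in K(X)$.

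We obtain:

**Theorem 5.2** *Let $y$ be any Brjuno number, and let $X$, $r$ and $\varepsilon$ be as above.*

*(a) For each fixed $|z_0|<r$, the function $q\mapsto h_G(q,z_0)$ belongs to the space $\mathcal C^1_{hol}(K(X),\mathbb C)$, which is quasianalytic at $\lambda$.*

*(b) Let $G_1,G_2$ be two maps as in Risler's theorem. If $u_{G_1}$ and $u_{G_2}$ have the same Taylor series at $y$, then they coincide at every $x$ with $e^{2\pi ix}\in K(X)$.*

### 5.3 What is not proved

The summation process of Corollary 3.1 comes from the Hahn–Banach theorem. We have no closed formula for it comparable with Borel–Laplace summation.

The KAM curves of twist maps are not covered. The domains of [CMS] have holes of polynomial size. The flat series of Proposition 4.2, with $\omega(t)=\sqrt t$, belong to the corresponding spaces, so those spaces are not quasianalytic at any of their points on the circle. To apply Theorem 3.2 one would need $\mathcal C^1$-holomorphic dependence on a set such as that of Lemma 5.1.

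## Appendix

### A.1 Proof of Lemma 4.1

The set $Z$ is separated, by (3.1).

For large $j$, let $m_j^*$ be the least order of a root with $2^{j-1}\le|z_\Lambda|\le2^{j+3}$. Either this root is some $\Lambda_k$, and each $\Lambda_k$ occurs for at most five values of $j$, or $m_j^*\ge2^{(j-1)/2}$ by (3.1). Hence
$$\sum_j1/m_j^*<\infty. \tag{A.1}$$

*Claim.* Every interval $I\subset\{2^j\le|z|\le2^{j+2}\}$ with $|I|\ge C2^j/m_j^*$ contains at least $c|I|$ points of $Z$.

The interval $I$ is the image under $x\mapsto\cot\pi(x-y)$ of an interval $J$ near $y$, with $|J|\asymp4^{-j}|I|$. Consider the Farey fractions of order $M=2^{j+7}$. Two consecutive ones, with denominators $m$ and $m'$, satisfy $m+m'>M$. The gap between them has length
$$\frac1{mm'}\le\min\Big(\frac1M,\ \frac2{M\min(m,m')}\Big).$$
The first bound shows that the endpoints of any gap meeting $J$ correspond to $2^{j-1}\le|z|\le2^{j+3}$. Their denominators are thus at least $m_j^*$. In particular, the at most two gaps which stick out of $J$ have total length at most $4/(Mm_j^*)$.

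The interval $J$ contains at most $4t^2|J|+1$ fractions with denominator in $[t,2t)$. Sum over $t=2^lm_j^*<M/128$. The gaps adjacent to a fraction in $J$ with denominator less than $M/128$ have total length at most
$$\sum_t(4t^2|J|+1)\frac4{Mt}\le\frac{|J|}4+\frac8{Mm_j^*}.$$
If $|J|\ge48/(Mm_j^*)$, the remaining gaps cover at least half of $J$. Each has length at most $(128/M)^2=4^{-j}$. So $J$ contains at least $4^j|J|/2$ fractions of order $M$. They give points of $Z$, and the claim is proved.

Now let $(I_n)$ be disjoint intervals with $\#(Z\cap I_n)/|I_n|\to0$. We may ignore finitely many of them, and all those contained in a fixed bounded set. For each of the others, choose $j$ with $2^{j+1}<\sup_{I_n}|z|\le2^{j+2}$.

By the claim, $I_n$ contains neither of the intervals $\pm[2^j,2^{j+1}]$. So $I_n\subset\{2^j\le|z|\le2^{j+2}\}$. By the claim again, $|I_n|<C2^j/m_j^*$. The intervals with a given $j$ therefore contribute at most $C/m_j^*$ to the series defining long sequences. By (A.1), the sequence $(I_n)$ is not long. $\square$

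### A.2 Proof of Lemma 5.1

The series $\sum\ell_k/m_k$ converges. Choose $\xi_k\downarrow0$ such that $\sum\ell_k/(\xi_km_k)<\infty$. Put
$$w(\Lambda_k)=\omega(m_k)+\xi_km_k\quad(k\ge1),\qquad w(\Lambda)=\omega(m(\Lambda))\quad\text{otherwise}.$$
This function is admissible, and $\sum\ell_k/w_k<\infty$.

Let $x\in X_\gamma\cap(0,1)$. It is irrational, and its convergents $n'_k/m'_k$ satisfy
$$\log m'_{k+1}\le\log(1/\gamma)+w(e^{2\pi in'_k/m'_k}). \tag{A.2}$$
Let $h$ be the first index at which the partial quotients of $x$ and $y$ differ. For $k\le h-2$, the $k$-th Brjuno terms of $x$ and $y$ are equal.

A rational number has two continued fraction expansions, which differ only at the end. So for $k\ge2$, an equality $n'_k/m'_k=n_l/m_l$ forces $|k-l|\le1$ and $k\le h+1$. Consequently, for $k_1\ge2$,
$$\sum_{k\ge k_1}\frac{\log m'_{k+1}}{m'_k}\le\sum_{k\ge k_1}\frac{\ell_k}{m_k}+3\xi_{k_1-1}+\sum_{k\ge k_1}t_k,$$
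where
$$t_k=\frac{\min\big(\log m'_{k+1},\ \log(1/\gamma)+\omega(m'_k)\big)}{m'_k}.$$

Call $k$ a *jump* if $\log m'_{k+1}>\sqrt{m'_k}$. If $k$ is not a jump, then $t_k\le(m'_k)^{-1/2}$. If it is, we use
$$t_k\le\frac{\log(1/\gamma)}{m'_k}+\frac1{\log(m'_k+2)}.$$
For each jump $k\ge k_1$ except the first, the last term is at most $(m'_l)^{-1/2}$, where $l$ is the preceding jump. Therefore
$$\sum_{k\ge k_1}t_k\le\frac1{\log(m'_{k_1}+2)}+C_\gamma\sum_{k\ge k_1}(m'_k)^{-1/2}.$$
Since $m'_k\ge2^{(k-1)/2}$, this tends to $0$ as $k_1\to\infty$, uniformly in $x$. Each individual term of the Brjuno series is bounded on $X_\gamma$, by (A.2). $\square$
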